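\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,geometry,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{quest}{Question}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\tO}{\tilde O}
\newcommand{\ms}[1]{\mathsf{#1}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\om}{^{\otimes m}}

\begin{document}
\title{Exact Location and Two-Point Concentration of the\\ Domination Number of Random Regular Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every sufficiently large fixed $d$ we determine the domination number of the random $d$-regular graph up to a bounded error: it equals $\alpha n+(\log n)/(2y)+O(1)$ in probability, for explicit constants $\alpha=\alpha(d)$ and $y=y(d)$. Moreover, it takes one of two consecutive values with probability at least $1-d^{-2}$. Thus two-point concentration, which breaks down in $G_{n,p}$ at average degree about $n^{1/3}$, survives in regular graphs of bounded degree, apart from a small and unavoidable failure probability.

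The proof applies the second moment method to clusters of dominating sets. Its main ingredient is an entropy inequality for pairs of clusters.
\end{abstract}

\section{Introduction}
How much does the optimum of a hard problem on a random graph fluctuate, and around which value? For the clique number and the chromatic number there are wide ranges of densities in which only two values occur~\cite{BE,Luc,AK}. Answers of this precision are rare for parameters of linear size in graphs of bounded degree, where the expected number of solutions usually does not even predict the leading term. In this paper we obtain such an answer for the domination number.

A vertex set $S$ \emph{dominates} a graph $G$ if all other vertices have a neighbor in $S$, and the domination number $\gamma(G)$ is the minimum size of such a set. Two-point concentration of $\gamma(G_{n,p})$ was proved for successively smaller $p$ by Weber~\cite{Web}, by Wieland and Godbole~\cite{WG}, and by Glebov, Liebenau and Szab\'o~\cite{GLS}. Bohman, Warnke and Zhu~\cite{BWZ} reached $p\ge(\log n)^3n^{-2/3}$ and showed that the exponent $2/3$ is optimal. They asked for the location and the spread of $\gamma$ in sparser random graphs, and raised the possibility that the spread is largely caused by the randomness of the number of edges.

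We remove all randomness from the degrees, and study the uniformly random $d$-regular graph $G_{n,d}$ with $d$ fixed and $dn$ even. Molloy and Reed~\cite{MR} bounded $\gamma(G_{n,3})$, and further bounds come from greedy algorithms~\cite{DW} and from entropy~\cite{BS}. For large $d$ one has $\gamma(G_{n,d})=(1+o_d(1))n(\log d)/d$, see Alon and Wormald~\cite{AW}. To our knowledge, for every $d\ge3$ the best upper and lower bounds in the literature differ by a positive multiple of $n$.

Our main result reduces this gap to a constant for all large $d$. To state it, define for $x>0$
\begin{equation}\label{eq:def}
\begin{gathered}
t=\frac1{(1+x)^{d-1}-1},\qquad z=\frac{x/t}{(1+x+t)^{d-1}-(1+x)^{d-1}},\qquad Q=(1+x)^2+2xt+zt(2+t),\\
y=-\log z,\qquad \alpha=\frac{x(1+x+t)-(\frac d2-1)zt(2+t)}{Q},\qquad \Phi=-\log t-\Bigl(\frac d2-1\Bigr)\log Q .
\end{gathered}
\end{equation}
From now on $x$ is the smallest solution of $\Phi+y\alpha=0$ with $|dx-\log d+2\log\log d|\le1$. Such a solution exists for large $d$, see Section~\ref{sec:key}.

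\begin{theorem}[Exact location and two-point concentration]\label{thm:main}
There is $d_0$ such that the following holds for every fixed $d\ge d_0$.
\begin{enumerate}
\item[(i)] The sequence $\gamma(G_{n,d})-\alpha n-(\log n)/(2y)$ is tight.
\item[(ii)] There is $\hat k=\hat k(n,d)$ such that $\Pr\bigl(\gamma(G_{n,d})\in\{\hat k,\hat k+1\}\bigr)\ge1-d^{-2}$ for all large $n$.
\end{enumerate}
\end{theorem}
\noindent
For fixed $d$ the probability in (ii) cannot tend to one, even if we allow more values.
\begin{lemma}[No concentration on a fixed number of values]\label{lem:anti}
For fixed $d\ge d_0$ and $w\in\mathbb N$ there is $c>0$ such that $\max_k\Pr\bigl(\gamma(G_{n,d})\in[k,k+w]\bigr)\le1-c$ for all large $n$.
\end{lemma}

Formula~\eqref{eq:def} is of the type produced by the cavity method with one step of replica symmetry breaking~\cite{MP}. This non-rigorous method was applied to dominating sets by Habibulla~\cite{Hab}, following the replica symmetric analysis in~\cite{ZHZ}. The recent proofs of the M\'ezard--Parisi formula~\cite{OAI,Pan} concern the leading term in other models, such as diluted spin glasses and $K$-sat.

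The closest rigorous result is the theorem of Ding, Sly and Sun~\cite{DSS}, who proved the analogue of (i) for the independence number. From them we take the plan of encoding clusters by messages, reaching the encoding by coarsening an optimal set, and computing two moments; see also~\cite{BH}. The execution is different, since a domination constraint involves a whole neighborhood instead of an edge. We solve the second moment optimization by a direct entropy inequality, and we control all effects of cycles by a single counting estimate.

\subsection{Organization of the paper}
The next subsection explains why dominating sets are the wrong objects to count. Section~\ref{sec:key} defines the right ones and proves the entropy inequality. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof} and Lemma~\ref{lem:anti} in Section~\ref{sec:anti}. Section~\ref{sec:conc} lists some open questions.

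\subsection{Clustering difficulty at bounded degree}
This subsection is informal. In~\cite{GLS,BWZ} the domination number sits at the expectation threshold, where the expected number of dominating sets passes one. In a typical dominating set of that size, a member is the only dominator of about $\log^2d$ vertices, and this number is roughly Poisson distributed. So a fraction $e^{-(1+o(1))\log^2d}$ of the members serve just one vertex, and can be moved to any other neighbor of it.

When $d$ is a power of $n$ there are no such members. For fixed $d$ there are linearly many, so minimum dominating sets come in exponentially large clusters. The expectation threshold is then too small by a linear amount, see the end of Section~\ref{sec:key}. To count each cluster once, we replace every movable member by the block of its possible positions.

Two problems arise. First, pairs of clusters lead to a non-concave optimization over distributions on $81$ edge colors, which must be solved exactly, because any error is multiplied by $n$ in the exponent. Second, blocks describe dominating sets faithfully only where the graph is a tree, and we can afford to lose only a constant factor to cycles. In both cases we use that movable members are rarer than any power of $1/d$, which makes crude polynomial estimates sufficient for them.

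\section{Key ingredient: An entropy inequality for clusters}\label{sec:key}
Asymptotics in this section refer to $d\to\infty$. Set
\[L:=\log d,\qquad \eps:=\exp(-L^{3/2}).\]
We write $\poly$ for a positive quantity that is at most $d^{O(1)}$, and call a quantity \emph{negligible} if its absolute value is at most $d^{-\omega(1)}$. The symbol $\tO$ hides powers of $L$. Further, $\|\cdot\|$ is the $\ell^1$-norm, $H$ is entropy and $D$ is relative entropy.

For $x=(L-2\log L+s)/d$ with $|s|\le1$, expanding~\eqref{eq:def} gives $t=e^{-dx}(1+\tO(1/d))\sim e^{-s}L^2/d$ and
\[\alpha=x+\tO(d^{-2}),\qquad y=dt-\log x+\tO(1/d),\qquad \Phi=x-t-dxt+\tO(d^{-2}).\]
Hence $\Phi+y\alpha=x\log(e/x)-t+\tO(d^{-2})$ changes sign, and at every zero
\begin{equation}\label{eq:est}
x\sim L/d,\qquad t\sim L^2/d,\qquad y\sim L^2,\qquad \alpha\log(e/\alpha)=t+\tO(d^{-2}).
\end{equation}

\paragraph{Solutions.}
Each vertex sends along each of its half-edges an \emph{offer} $\ms o$, a \emph{request} $\ms r$, or a \emph{neutral} message $\ms n$. The rule is that of the classical algorithm for trees~\cite{CGH}: \emph{send an offer if a request arrives along some other half-edge; otherwise send $\ms n$ if an offer arrives along some other half-edge; otherwise send a request.}

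A half-edge that sends $a$ and receives $b$ has \emph{color} $c=ab$, with reverse $\bar c=ba$. A \emph{type} is a sequence $\tau=(c_1,\dots,c_d)$ of colors $c_i=a_ib_i$ obeying the rule. There are five kinds of types.
\begin{center}
\begin{tabular}{lll}
kind & receives & colors\\\hline
singleton & at least two requests & $\ms{oo},\ms{on},\ms{or}$\\
leaf & one request, some offer & one $\ms{nr}$, the rest $\ms{oo},\ms{on}$\\
twin & one request, no offer & one $\ms{rr}$, the rest $\ms{on}$\\
center & no request, no offer & all $\ms{rn}$\\
outer & no request, some offer & one $\ms{ro}$ or at least two $\ms{no}$, the rest $\ms{nn}$
\end{tabular}
\end{center}
The colors $\ms{rn},\ms{nr},\ms{rr}$ are \emph{rare}, and the other six are \emph{common}. A \emph{solution} on a $d$-regular multigraph assigns types to the vertices so that the two halves of each edge have reverse colors. Its rare edges form disjoint \emph{stars} (a center with $d$ leaves) and \emph{pairs} (two twins). Singletons, pairs and stars are called \emph{blocks}. The \emph{size} of a solution is its number of blocks, that is, the number of non-outer vertices minus the number of rare edges.

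A \emph{plain type} is either an outer type or a \emph{token}, which is any sequence of colors from $\{\ms{oo},\ms{on},\ms{or}\}$. Plain solutions are defined analogously. They correspond bijectively to dominating sets, the tokens being the members, and their size is the number of tokens.

\paragraph{Reference measures.}
With $(q_{\ms n},q_{\ms o},q_{\ms r})=(1,x,t)$, let
\begin{equation}\label{eq:nu}
\nu(\tau)=\frac tQ\,z^{\mathbf 1\{\tau\text{ not outer}\}}\prod_{i=1}^dq_{b_i},\qquad \pi(ab)=\frac{q_aq_b}{Q}\,z^{\mathbf 1\{ab\text{ rare}\}} .
\end{equation}
The inputs $b_2,\dots,b_d$ producing $a_1=\ms r,\ms n,\ms o$ have total $q$-weight $1$, $1/t$, $x/(tz)$, respectively, and
\begin{equation}\label{eq:ind}
\mathbf 1\{\tau\text{ not outer}\}=\mathbf 1\{a_1=\ms o\}+\mathbf 1\{c_1\text{ rare}\}.
\end{equation}
So $\nu$ is a probability measure under which each $c_i$ has law $\pi$. Replacing $z,Q$ by
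\[z_0=\frac{x}{t(1+x+t)^{d-1}},\qquad Q_0=(1+x)^2+2xt\]
in~\eqref{eq:nu} gives a law $\nu_0$ on plain types with marginal $\pi_0$ on the common colors. Define $y_0,\Phi_0$ from $z_0,Q_0$ as in~\eqref{eq:def}. The quantities $y_0-y$, $\Phi_0-\Phi$ and $\|\nu-\nu_0\|$ all lie in $[0,\poly\cdot z]$.

Let $m\in\{1,2\}$. We view an $m$-tuple of types as a sequence of $d$ colors with $m$ coordinates each. For a law $\mu$ on such tuples, let $\pi_\mu$ be the law of $c_i$ for a uniformly random $i$. We call $\mu$ an \emph{$m$-profile} if $\pi_\mu(c)=\pi_\mu(\bar c)$ for all $c$. In the configuration model, that is, for a uniform perfect matching of $dn$ half-edges, Stirling's formula shows that the expected number of $m$-tuples of solutions with a given feasible empirical profile $\mu$ is
\begin{equation}\label{eq:count}
\exp\{n\Sigma(\mu)+O_d(\log n)\},\qquad\text{where }\ \Sigma(\mu):=H(\mu)-\tfrac d2H(\pi_\mu).
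\end{equation}
Let $|\mu|$ be the total size divided by $n$, a linear function of $\mu$. In $\E_\mu\log\nu\om-\frac d2\E_{\pi_\mu}\log\pi\om$ the terms $\log q$ cancel by symmetry, and therefore
\begin{equation}\label{eq:Psi}
\Sigma(\mu)=m\Phi+y|\mu|-\Psi(\mu),\qquad\text{where }\ \Psi(\mu):=D(\mu\|\nu\om)-\tfrac d2D(\pi_\mu\|\pi\om).
\end{equation}
Both formulas hold for plain profiles, with $\Phi_0,y_0$ and the analogous $\Psi_0$.

\begin{theorem}\label{thm:ent}
For every large $d$ there is $c_d>0$ such that the following holds.
\begin{enumerate}
\item[(a)] Every plain $1$-profile satisfies $\Psi_0(\mu)\ge\|\mu-\nu_0\|^2/(10d^2)$.
\item[(b)] Let $\mu$ be an $m$-profile such that $\|\pi_\mu-\pi\om\|\le\eps$ and, if $m=2$, both marginals of $\pi_\mu$ are at most $2\pi$. Then $\Psi(\mu)\ge c_d\|\mu-\nu\om\|^2$.
\item[(c)] Let $\mu\ne\nu^{\otimes2}$ be a $2$-profile with both marginals $\nu$. If the event that only the second type is outer has probability at least $d^{-5/4}$, then $\Psi(\mu)>0$.
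\end{enumerate}
\end{theorem}

We shall use the variational bound $D(\mu\|\mu')\ge\E_\mu g-\log\E_{\mu'}e^g$. We shall also use that $\phi(a,b):=a\log(a/b)-a+b$ is homogeneous and subadditive, with
\begin{equation}\label{eq:phi}
\phi(a,b)=\sup_h\bigl\{ha-b(e^h-1)\bigr\}\ge\frac{(a-b)^2}{2\max\{a,b\}} .
\end{equation}

We begin with plain profiles. For an $m$-tuple of plain types, let $\sigma\in\{0,1\}^m$ indicate the coordinates that are tokens, and let $\sigma_i\in\{0,1\}^m$ indicate those in which $b_i=\ms o$. Averaging over permutations of the half-edges preserves $\pi_\mu$ and does not decrease $\Sigma$, so it suffices to treat exchangeable profiles.

\begin{lemma}[Dominating sets]\label{lem:plain}
Let $\mu$ be an exchangeable plain $m$-profile. If $m=2$, assume that given $\sigma=00$ each coordinate of $\sigma_1$ has mean within $1/d$ of $x$, and that $\sigma_1=11$ has conditional probability at most $0.6x$. Then $\Psi_0(\mu)\ge D(\pi_\mu\|\pi_0\om)/(8d)$.
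\end{lemma}
\begin{proof}
Write $K(\cdot)$ and $K(\cdot\mid\cdot)$ for the (conditional) relative entropy of the law of a variable under $\mu$ with respect to its law under $\nu_0\om$. Write $\E_0$ for expectation under $\nu_0\om$. Put $K_0=K(\sigma)$, $K_1=K(\sigma_1\mid\sigma)$ and $K_*=K(\sigma,\sigma_1,\dots,\sigma_d)$.

\smallskip\noindent\textbf{Step 1: $K_*\ge K_0+(d-o(1))K_1$.}
Condition on a value of $\sigma$. Let $h$ be the density of $\sigma_1$ with respect to its reference law, and $\kappa$ the corresponding relative entropy. The relative entropy of $(\sigma_1,\dots,\sigma_d)$ is at least $d\kappa-\log\E_0\prod_ih(\sigma_i)$, so it suffices to show that $\E_0\prod_ih(\sigma_i)\le1+o(\kappa)$.

In a token coordinate the $d$ reference bits are independent, so we may average $h$ over that coordinate. In an outer coordinate their law is $(\mathrm{Ber}((1-u)p)^{\otimes d}-u\delta_{\mathbf 0})/(1-u)$, where $u=(1+x)^{-d}=\tO(1/d)$ and $p=x+\tO(d^{-2})$ is the mean of each bit. By the remainder formula for linear interpolation there is a random $\zeta\in[0,1]$ such that, for smooth $F$,
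\[\mathcal LF:=\frac{F(u)-uF(1)}{1-u}=F(0)-\frac u2\,\E F''(\zeta).\]
With no outer coordinate our expectation equals $1$. With one it equals $\mathcal Lf^d$, where $f(s)$ is the mean of $h$ under $\mathrm{Ber}((1-s)p)$. Since $f$ is affine and non-negative on $[0,1]$ with $f(0)=1$, we have $\mathcal Lf^d\le1$.

With two outer coordinates the expectation is $(\mathcal L\otimes\mathcal L)f^d$ for the analogous bi-affine function $f(s,s')$. As $f^d$ is convex in each variable, this is at most $1+u^2\max|\partial_s^2\partial_{s'}^2f^d|$. Let $w$ be the $\ell^1$-distance between the two laws of $\sigma_1$. Both put mass $O(x)$ outside $00$, so $w=O(x)$ and $w^2=O(x\kappa)$ by~\eqref{eq:phi}. The non-constant coefficients of $f$ are $O(w)$. Evaluating $f$ at the corners of $[0,1]^2$, our assumption gives $0\le f\le1+0.7x$. The excess over $1$ is therefore at most
\[u^2d^{0.7}\cdot O(d^2w^2+d^3w^3+d^4w^4)=\tO(d^{-0.3})\,\kappa .\]

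\smallskip\noindent\textbf{Step 2: $K_1\ge(1-\tO(d^{-2}))K_0$.}
Now let $h$ be the density of $\sigma$. By symmetry $\sigma_1$ has the same law as $\sigma$, so $K_0+K_1\ge2K_0-\log\E_0h(\sigma)h(\sigma_1)$. In one coordinate, the values $00,01,10,11$ of $(\sigma,\sigma_1)$ have reference weights $1,x(1+t),x(1+t),x^2$. Their correlation $\varrho$ is thus negative, with $|\varrho|=\tO(d^{-2})$. Expand $h$ in the product orthonormal basis. The terms of degree one contribute non-positively, so
\[\E_0h(\sigma)h(\sigma_1)\le1+\varrho^2\,\E_0(h-1)^2\le1+\varrho^2d^2K_0 .\]
The last step is Pinsker's inequality, as every value of $\sigma$ has reference probability at least $2d^{-2}$.

\smallskip\noindent\textbf{Step 3: Requests.}
By Steps 1 and 2, the quantity $\psi:=K_*-\frac d2(K_0+K_1)$ satisfies $\psi\ge K_1/2$ and $K_*\le4d\psi$. Let $e=(\sigma,\sigma_1)$ and $\beta=K(b_1\mid e,a_1)-K(a_1\mid e)$. Under $\nu_0\om$, given $\sigma,\sigma_1,\dots,\sigma_d$, the $a_i$ are determined and the $b_i$ are independent, with laws depending only on $(\sigma,\sigma_i)$. Convexity therefore gives
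\[D(\mu\|\nu_0\om)\ge K_*+dK(b_1\mid e,a_1),\qquad K(b_1\mid e,a_1)\ge K(b_1\mid e)=K(a_1\mid e),\]
where the equality holds by symmetry. Hence $\beta\ge0$ and $\Psi_0\ge\psi+d\beta/2$. Since $K(e,a_1)\le K_*$, we conclude that $D(\pi_\mu\|\pi_0\om)=K(e)+2K(a_1\mid e)+\beta\le2K_*+\beta\le8d\Psi_0$.
\end{proof}

We also need an infinitesimal version. Let $n_c(\tau)$ count the half-edges of color $c$ in $\tau$, and for a function $f$ on colors put $g(\tau)=\sum_if(c_i)$. We claim that $\E_0g^2\ge\|f\|^2/\poly$.

For $m=1$, take the count vectors of outer types with one, two and three offers, the most likely count vector of a token, and the two vectors obtained from it by changing one $\ms{on}$. These six integer vectors are linearly independent and each has probability at least $1/\poly$, so the claim follows from Cramer's rule. In general $\E_0g^2=d\langle f,(\Id+(d-1)M_0\om)f\rangle$ in $L^2(\pi_0\om)$, where $M_0$ is the reversible Markov kernel giving the law of $c_2$ given $c_1$. By the case $m=1$ its spectrum lies in $[-(1-1/\poly)/(d-1),1]$. This interval is closed under products, which proves the claim for $m=2$.

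Thus for every reversal-symmetric vector $\delta$ on the common colors with sum zero, there is $f$ with $\|f\|\le\poly\cdot\|\delta\|$ and $\E_0gn_c=d\delta(c)$ for all $c$. In particular $\E_0g=0$. For small $s$ the plain profile $(1+sg)\nu_0\om$ has color law $\pi_0\om+s\delta$. Letting $s\to0$ in Lemma~\ref{lem:plain} gives
\begin{equation}\label{eq:hess}
\tfrac12\E_0g^2-\tfrac d4\chi\ge\frac{\chi}{16d},\qquad\text{where }\ \chi:=\sum_c\frac{\delta(c)^2}{\pi_0\om(c)}\ge\|\delta\|^2 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:ent}]
\textbf{(a)} Lemma~\ref{lem:plain} gives $D(\mu\|\nu_0)\le(1+4d^2)\Psi_0(\mu)$. Now apply Pinsker's inequality.

\smallskip\noindent\textbf{(b)} For a color $c$, let $J(c)\subseteq[m]$ be the set of its rare coordinates, and put $J(\tau)=\bigcup_iJ(c_i)$. Write $\phi_\tau=\phi(\mu(\tau),\nu\om(\tau))$ and $\phi_c=\phi(d\pi_\mu(c),d\pi\om(c))$. Split $\sum_\tau\phi_\tau=V_0+V_1$ and $\frac12\sum_c\phi_c=E_0+E_1$, where the index $0$ collects the terms with $J=\emptyset$. Then $\Psi=V_0+V_1-E_0-E_1$. We first show that
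\begin{equation}\label{eq:rare}
E_1\le\bigl(1-\tfrac1{4d}\bigr)V_1 ,
\end{equation}
by charging each star edge mostly to its leaf.

Call a color with $J(c)\ne\emptyset$ \emph{central} if all its rare coordinates are $\ms{rn}$. Let $w(c)=\frac1{2d}$ if $c$ is central, $w(c)=1-\frac1{2d}$ if $\bar c$ is central, and $w(c)=\frac12$ otherwise. By symmetry $E_1=\sum_{J(c)\neq\emptyset}w(c)\phi_c$. For $J\ne\emptyset$ put $w_J(\tau)=\sum_{i:J(c_i)=J}w(c_i)$. If $\tau$ is a center in all coordinates of $J$, then $w_J(\tau)\le\frac12$. Otherwise the sum has at most one term. So always $w_J(\tau)\le1-\frac1{2d}$. Subadditivity gives $\phi_c\le\sum_\tau n_c(\tau)\phi_\tau$, which proves~\eqref{eq:rare} for $m=1$.

For $m=2$ and $|J(c)|=1$ we need a better bound. Write $d\pi_\mu(c)=a'+a''$ and $d\pi^{\otimes2}(c)=b'+b''$, separating the contributions of $|J(\tau)|=1$ and $|J(\tau)|=2$. Common colors have $\pi$-mass at least $d^{-2}$. Hence $b''/b'$ is negligible, and the assumption on the marginals gives $h:=\log\frac{a'+a''}{b'+b''}\le O(L)$. We claim that
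\begin{equation}\label{eq:split}
\phi_c\le\bigl(1+\tfrac1{4d}\bigr)\phi(a',b')+\tfrac15\phi(a'',b'').
\end{equation}
By continuity we may assume $h>-\infty$. With $G_\lambda=\lambda(e^{h/\lambda}-1)$ we have $\phi_c=h(a'+a'')-(b'+b'')G_1$, while $\lambda\phi(a,b)\ge ha-bG_\lambda$ by~\eqref{eq:phi}. So it suffices that $b'(G_1-G_{1+1/(4d)})\ge b''(G_{1/5}-G_1)$. This holds because, for $\frac15\le\lambda\le2$, the derivative $-\partial_\lambda G_\lambda=\int_0^{h/\lambda}se^s\,ds$ lies between $\Omega(\min\{h^2,1\})$ and $\poly\cdot\min\{h^2,1\}$.

Now apply subadditivity to both terms of~\eqref{eq:split}, and directly to $\phi_c$ when $|J(c)|=2$. If $|J(\tau)|=1$, then $\phi_\tau$ gets coefficient at most $(1+\frac1{4d})(1-\frac1{2d})$. If $|J(\tau)|=2$, then it gets $w_{\{1,2\}}+\frac15(w_{\{1\}}+w_{\{2\}})$. This is at most $\frac9{10}$ unless $w_{\{1,2\}}>\frac12$. In that case $\tau$ consists of two leaves with the same rare half-edge, and $w_{\{1\}}=w_{\{2\}}=0$. This proves~\eqref{eq:rare}.

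We turn to the common colors. Let $\Delta=\sum_{J(\tau)\ne\emptyset}|\mu(\tau)-\nu\om(\tau)|$. Both measures give these $\tau$ mass at most $2d\eps$, so~\eqref{eq:phi} and Cauchy--Schwarz give $\Delta^2\le8d\eps V_1$. Restrict $\pi_\mu-\pi\om$ to $J(c)=\emptyset$, and subtract a multiple of $\pi_0\om$, of norm at most $\Delta$, to get a vector $\delta$ with sum zero. Take $f,g$ as in~\eqref{eq:hess}. Then $g$ is negligible, $d\sum_cf(c)\delta(c)=\E_0g^2$, and $\nu\om(\tau)\le(1+\eps)\nu_0\om(\tau)$ when $J(\tau)=\emptyset$. By~\eqref{eq:phi} and Taylor expansion,
\[V_0\ge\sum_{J(\tau)=\emptyset}\bigl[(\mu-\nu\om)g-\nu\om(e^g-1-g)\bigr](\tau)\ge\tfrac12\E_0g^2-\mathrm{Err},\qquad E_0\le\tfrac d4\chi+\mathrm{Err},\]
where $\mathrm{Err}=\poly\cdot(\eps\|\delta\|^2+\|\delta\|\Delta+\Delta^2)$. Together with~\eqref{eq:hess} and~\eqref{eq:rare} this yields
\[\Psi\ge\frac{\|\delta\|^2}{16d}+\frac{\Delta^2}{32d^2\eps}-2\,\mathrm{Err}\ge\frac{\|\delta\|^2+\Delta^2}{20d}.\]
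It follows that $D(\pi_\mu\|\pi\om)=O_d(\Psi)$, and hence $D(\mu\|\nu\om)=O_d(\Psi)$. Pinsker's inequality gives (b).

\smallskip\noindent\textbf{(c)} Suppose that $\Psi(\mu)\le0$, so that $\Sigma(\mu)\ge0$. Replace all rare colors by $\ms{oo}$ and average over permutations, to get an exchangeable plain profile $\mu'$. The replacement affects mass at most $\poly\cdot z$, so $\Sigma(\mu')\ge-e^{-L^2/2}$ and $\Psi_0(\mu')\le e^{-L^2/3}$. If Lemma~\ref{lem:plain} applies to $\mu'$, then $\|\pi_\mu-\pi^{\otimes2}\|\le\eps$, and (b) gives a contradiction. It remains to check its assumption.

With $e=(\sigma,\sigma_1)$ we have $H(\mu')\le H(\sigma,\sigma_1,\dots,\sigma_d)+dH(b_1\mid e,a_1)$, and by symmetry $H(\pi_{\mu'})\ge H(e)+2H(b_1\mid e,a_1)$. Let $\rho$ be the law of $\sigma_1$ given $\sigma=00$. Let $q$ be the probability that $d$ independent samples from $\rho$ contain a $1$ in each coordinate. Given $\sigma=00$, the actual $\sigma_i$ always do so. Hence
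\begin{equation}\label{eq:crude}
-e^{-L^2/2}\le H(\sigma,\sigma_1,\dots,\sigma_d)-\tfrac d2H(e)\le H(\sigma)-\tfrac d2I(\sigma;\sigma_1)+\Pr(\sigma=00)\log q .
\end{equation}
Each coordinate of $\sigma$ has mean $\alpha$, up to a negligible error. So the mutual information $I(\sigma;\sigma_1)$ is $\tO(d^{-2})$, and by~\eqref{eq:phi} $\rho$ is within $\tO(d^{-3/2})$ of the law of $\sigma$. With $\beta=\Pr(\sigma=10)\ge d^{-5/4}$, this gives $1-q=t(2-e^{-d\beta})+\tO(d^{-3/2})$. Also $H(\sigma)\le t+\beta\log(e^2\alpha/\beta^2)+\tO(d^{-2})$ by~\eqref{eq:est}. Now~\eqref{eq:crude} implies
\[t(1-e^{-d\beta})\le\beta\log(e^2\alpha/\beta^2)+\tO(d^{-3/2}).\]
For $\beta\le5/d$ the left side is at least $\beta L^2/6$ and the right side is $O(\beta L)$. For $5/d\le\beta\le\alpha/2$ the left side is at least $0.99t$ and the right side is at most $(\frac12+o(1))t$. Thus $\beta>\alpha/2$, and $\rho$ satisfies the assumption of Lemma~\ref{lem:plain}.
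\end{proof}

We remark that $\alpha n$ lies linearly above the expectation threshold. Indeed, $\Phi_0+y_0\alpha\ge\Phi_0-\Phi\ge z$. A perturbation $(1+g)\nu_0$ as above, with token density $\alpha-z^2$, has $\Psi_0\le\E_0g^2\le\poly\cdot z^2$ and therefore $\Sigma>0$. So in the configuration model the expected number of dominating sets of that density is exponentially large.

\section{Location and concentration: Proof of Theorem~\ref{thm:main}}\label{sec:proof}
From now on $d$ is large and fixed, and $n\to\infty$; whp means with probability tending to one. We write $\Pr,\E$ for the configuration model, and $\Pr_R,\E_R$ after conditioning on having no cycle of length at most $R$, where $R\ge2$ is fixed. Thus $\Pr_2$ is the law of $G_{n,d}$. Under $\Pr$ the numbers of $\ell$-cycles converge to independent Poisson variables with means $\lambda_\ell=(d-1)^\ell/(2\ell)$, see~\cite{Bol}. In particular, the conditioning event has probability bounded away from zero.

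\begin{lemma}[Main technical result]\label{lem:tech}
For each $R\ge2$ there is $C_R=C_R(d)>0$ with the following property. Put $\Lambda_k=C_Rn^{-1/2}e^{y(k-\alpha n)}$ and $\eta_R=d^{-0.7(R+1)}$. For integers $k=\alpha n+(\log n)/(2y)+O(1)$,
\[(1-\eta_R)\frac{\Lambda_k}{1+\Lambda_k}-o(1)\le\Pr_R(\gamma\le k)\le2\Lambda_k+o(1).\]
\end{lemma}
\noindent
Conditioning on short cycles to reduce the variance is an idea of Robinson and Wormald~\cite{RW}. We undo the conditioning by a standard switching, see Appendix~\ref{apx}.
\begin{lemma}\label{lem:switch}
Fix $R$ and non-negative integers $j_3,\dots,j_R$ with sum $j$. Let $G$ be $G_{n,d}$ conditioned on having exactly $j_\ell$ cycles of length $\ell$, for $3\le\ell\le R$. Then $G$ can be coupled with a graph $G'$ of law $\Pr_R$ so that whp $|\gamma(G)-\gamma(G')|\le2j$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $R=2$, and let $\hat k$ be minimal with $\Lambda_{\hat k}\ge e^{-y/2}$. By Lemma~\ref{lem:tech},
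\[\Pr_2\bigl(\gamma\notin\{\hat k,\hat k+1\}\bigr)\le3e^{-y/2}+d^{-2.1}+o(1),\]
which proves (ii). The same lemma bounds the lower tail in (i). For the upper tail fix $\theta>0$. Choose $R$ with $\eta_R<\theta$, and then $j$ such that $G_{n,d}$ has more than $j$ cycles of length at most $R$ with probability below $\theta$. For this $R$, let $k$ be minimal with $\Lambda_k\ge1/\theta$. Lemmas~\ref{lem:tech} and~\ref{lem:switch} give $\Pr_2(\gamma>k+2j)\le3\theta+o(1)$.
\end{proof}

To prove Lemma~\ref{lem:tech} we need some definitions. A block is \emph{strong} if it is a singleton receiving more than $50$ requests, and \emph{weak} otherwise. A solution with profile $\mu$ is \emph{tame} if $\|\pi_\mu-\pi\|\le\eps$ and it has at most $\eps n$ weak blocks. It is \emph{typical} if $\|\mu-\nu\|\le n^{-2/5}$. Under $\nu_0$ a token receives a binomial number of requests with mean $(1+o_d(1))L^2$, so typical solutions are tame.

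For two solutions whose sets of non-outer vertices are $B$ and $B'$, the second is \emph{far} from the first if $|B\setminus B'|\ge d^{-5/4}n$. Let $Z_k$ count the tame solutions of size $k$. Let $Y_k$ count the ordered far pairs of typical solutions of size $k$.

\begin{lemma}[Moments]\label{lem:mom}
For a suitable $C_R>0$, uniformly for $|k-\alpha n|\le n^{1/3}$,
\[\E Z_k=\Theta(\Lambda_k),\qquad\E_RZ_k=(1+o(1))\Lambda_k,\qquad\E_RY_k\le(1+\eta_R/2+o(1))\Lambda_k^2 .\]
For all $k$ we have $\E Z_k\le n^{O(1)}\Lambda_k$, and atypical solutions contribute at most $e^{-\Omega(n^{1/5})}\Lambda_k$ to $\E Z_k$.
\end{lemma}

A \emph{relaxed solution} may also contain \emph{redundant} blocks, which violate the message rule and count as weak. These are singletons and pairs in which every vertex has a half-edge of color $\ms{oo}$, and all half-edges have color $\ms{oo}$ or $\ms{on}$, apart from the $\ms{rr}$ edge of a pair. Size and tameness are defined as before.

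Contracting all rare edges gives the \emph{contracted multigraph}, whose nodes are the blocks and the outer vertices. An \emph{obstruction of order $s\ge1$} is a subgraph of it with $s$ nodes and $s$ edges, in which at least $s/20$ nodes are weak blocks. Let $X_k$ count the pairs consisting of a tame relaxed solution of size $k$ and an obstruction that contains all its redundant blocks (if there are any).

\begin{lemma}[Correspondence]\label{lem:cor}
If a solution of size $k$ has no obstruction, then $\gamma\le k$. Conversely, under $\Pr_R$ whp either $\gamma>\alpha n+\sqrt n$ or $Z_\gamma+X_\gamma\ge1$.
\end{lemma}
\begin{lemma}[Counting Estimate]\label{lem:obs}
For all $k$ we have $\E X_k\le\E Z_k$. Uniformly for $|k-\alpha n|\le n^{1/3}$ we have $\E_RX_k\le(d^{-9(R+1)}+o(1))\Lambda_k$.
\end{lemma}
\begin{lemma}[Isolation]\label{lem:iso}
Call a typical solution \emph{isolated} if all other typical solutions are far from it. Under $\Pr_R$, the expected number of non-isolated typical solutions of size $k$ is $o(\E Z_k)$.
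\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:tech}]
Lemmas~\ref{lem:mom}--\ref{lem:obs} give
\[\Pr_R(\gamma\le k)\le o(1)+\sum_{k'\le k}\E_R(Z_{k'}+X_{k'})\le2\Lambda_k+o(1).\]
Let $Z'$ count the isolated typical solutions of size $k$ without an obstruction. By Lemmas~\ref{lem:mom}, \ref{lem:obs} and~\ref{lem:iso} we have $\E_RZ'\ge(1-d^{-9(R+1)}-o(1))\Lambda_k$. Moreover $(Z')^2\le Z_k+Y_k$. The lower bound now follows from $\Pr_R(\gamma\le k)\ge\Pr_R(Z'>0)\ge(\E_RZ')^2/\E_R(Z')^2$.
\end{proof}

\subsection{Deferred proofs and estimates}
A \emph{pattern} is the part of a relaxed solution that consists of the colors of all half-edges and the rare edges. The probability that the random matching extends a given pattern to a relaxed solution depends only on the number of half-edges of each color. We call it the \emph{weight} of the pattern. Conditional on this event, the common half-edges are matched uniformly subject to their colors. In a tame pattern each common color occurs at least $n/d$ times. Therefore
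\begin{equation}\label{eq:edge}
\text{any $j\le n/d^2$ given common edges are present with conditional probability at most $(2d/n)^j$.}
\end{equation}

Call a multigraph \emph{sparse} if every subgraph with $v\le\eps^{1/3}n$ vertices has at most $1.001v$ edges. Nodes of the contracted multigraph have degree at most $d^2$. So with $j=\lfloor1.001v\rfloor+1$, given a tame pattern, the contracted multigraph fails to be sparse with probability at most
\[\sum_{v\le\eps^{1/3}n}\binom nv\binom{v^2d^4}{j}\Bigl(\frac{2d}n\Bigr)^j\le\sum_{v\le\eps^{1/3}n}\poly^v\Bigl(\frac vn\Bigr)^{\max\{1,v/1000\}}=o(1).\]
The rare edges form a forest, so the uncontracted multigraph is then sparse too. The same union bound without a pattern shows that the configuration model is whp sparse.

\subsubsection{Moments: Proof of Lemma~\ref{lem:mom}}
The last sentence of the lemma follows from~\eqref{eq:count}, \eqref{eq:Psi} and Theorem~\ref{thm:ent}(b). Likewise, by Theorem~\ref{thm:ent}(b), (c) and compactness, joint profiles at distance more than $n^{-2/5}$ from $\nu^{\otimes2}$ contribute $o(\Lambda_k^2)$ to $\E Y_k$. It remains to sum over color counts $N=(N_c)$ with $\|N-dn\pi\om\|\le dn^{3/5}$.

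\paragraph{A Gaussian formula.}
Call $N$ \emph{balanced} if $N_c=N_{\bar c}$ for all $c$, and $N_c$ is even when $c=\bar c$. Let $\mathcal M(N)$ be the number of matchings compatible with a coloring that has counts $N$. Let $S_n$ be the total count vector of $n$ independent samples from $\nu\om$. The counts $N$ determine the total size $k(N)$. By~\eqref{eq:nu}, the number $Z(N)$ of $m$-tuples of solutions with balanced counts $N$ satisfies
\begin{equation}\label{eq:ZN}
\E Z(N)=e^{mn\Phi+yk(N)}\cdot\Pr(S_n=N)\cdot\frac{\mathcal M(N)}{(dn-1)!!\prod_c\pi\om(c)^{N_c/2}} .
\end{equation}
Put $\xi(c)=(N_c-dn\pi\om(c))/(\pi\om(c)\sqrt{dn})$, viewed as an element of $L^2(\pi\om)$. By Stirling's formula, the last factor of~\eqref{eq:ZN} is asymptotic to a constant times $n^{a/2}e^{\langle\xi,\xi\rangle/4}$, where $a$ is the number of pairs $\{c,\bar c\}$ with $c\ne\bar c$.

For the middle factor we use the local limit theorem~\cite{Ric}. For sums of i.i.d.\ finitely supported lattice vectors, it says that the probability of a point of the supporting coset within $o(n^{2/3})$ of the mean is uniformly asymptotic to the Gaussian density times the covolume of the lattice. In the coordinates $\xi$ the covariance is $\Id+(d-1)M\om$ on mean-zero functions, where $M(c,c')=\nu(c_2=c'\mid c_1=c)$.

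To identify the lattice, note that each type uses colors from only one of the three classes
\[\{\ms{oo},\ms{on},\ms{or},\ms{nr},\ms{rr}\},\qquad\{\ms{no},\ms{nn},\ms{ro}\},\qquad\{\ms{rn}\}.\]
The lattice contains the difference of two unit vectors whenever their colors differ in one coordinate and within one class. For $\ms{oo},\ms{on},\ms{or}$ and for $\ms{no},\ms{nn}$, change one half-edge of a singleton or of an outer type. For the remaining colors, compare a leaf or twin with a singleton, or an outer type with one offer with one having two, and subtract the differences already found. So the lattice consists of all integer vectors with sum zero whose sum over each product of classes is divisible by $d$. It has full rank, and index $d^{3^m-1}$ among the integer vectors with sum zero.

Thus $\E Z(N)$ is asymptotically proportional to a Gaussian function of $\xi$. Its quadratic form is negative definite on symmetric vectors, by Theorem~\ref{thm:ent}(b) applied to profiles $(1+sg)\nu\om$ with $s\to0$.

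\paragraph{First moment.}
For $m=1$ and given $k$, the balanced vectors in the supporting coset are parametrized by four free integers: the numbers of stars, of pairs, of $\ms{or}$ edges and of $\ms{oo}$ edges. They form a translate of a fixed lattice. The local limit theorem contributes $n^{-4}$, Stirling's formula $n^{3/2}$, and the summation $n^2$. Since $\Phi=-y\alpha$, we obtain $\E Z_k\sim Cn^{-1/2}e^{y(k-\alpha n)}$ for some $C=C(d)>0$.

\paragraph{Second moment.}
Let $\cH$ be the space of mean-zero functions in $L^2(\pi)$. For $m=2$ fix the marginals $N^1,N^2$, and write $\xi=\xi^1\otimes1+1\otimes\xi^2+\zeta$ with $\zeta\in\cH\otimes\cH$. The covariance respects this orthogonal decomposition. With $A=\Id+(d-1)M\otimes M$ on $\cH\otimes\cH$, it follows that
\begin{equation}\label{eq:ratio}
\frac{\E Z(N)}{\E Z(N^1)\,\E Z(N^2)}\sim\kappa_n\,d^4(\det A)^{-1/2}\exp\bigl\{\tfrac14\langle\zeta,\zeta\rangle-\tfrac12\langle\zeta,A^{-1}\zeta\rangle\bigr\}.
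\end{equation}
Here $\kappa_n$ depends only on $dn$ and $\pi$, and $d^4=d^8/(d^2)^2$ comes from the indices.

The factor $d^4$ cancels in the sum over $N$, because the divisibility conditions select a coset of index $d^4$ among the balanced vectors with the given marginals. To see this, let $v=(e_{\ms{oo}}-e_c)\otimes(e_{c'}-e_{c''})$ with $c\in\{\ms{no},\ms{rn}\}$, where $e_c$ denotes a unit vector. Then $v+\bar v$ is balanced with zero marginals. The class sums of $\bar v$ vanish, while those of the vectors $v$ generate all integer $3\times3$ tables with zero margins.

To evaluate $\kappa_n$, repeat the calculation for arbitrary colorings of the matching, with no rule at the vertices. Then $S_n$ counts $dn$ independent colors, $A=\Id$, there are no divisibility conditions, and the prefactor in~\eqref{eq:ZN} changes but again cancels in the ratio. In this case the ratios sum to exactly $1$, since the numbers of colorings are not random.

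Let $T$ be the reversal operator, and let $\Pi=(\Id+T)/2$ be the projection onto symmetric vectors. Dividing the two Gaussian integrals over the range of $\Pi$, we find that the sum of~\eqref{eq:ratio} is at most $1+o(1)$ times the inverse square root of
\[\det A\cdot\det\bigl((2A^{-1}-\Id)\Pi+\Id-\Pi\bigr)=\det\bigl(\Id-(A-\Id)T\bigr)=\det\bigl(\Id-(d-1)P\otimes P\bigr).\]
Here $P(c,c')=M(\bar c,c')$, and all determinants are taken on $\cH\otimes\cH$. We show below that the eigenvalues of $P$ on $\cH$ have modulus at most $d^{-0.9}$. Writing $\delta_\ell=\operatorname{tr}P^\ell-1$, so that $|\delta_\ell|\le8d^{-0.9\ell}$, and expanding the logarithm of the determinant, we get
\[\E Y_k\le(1+o(1))(\E Z_k)^2\exp\Bigl\{\sum_{\ell\ge1}\lambda_\ell\delta_\ell^2\Bigr\}.\]

\paragraph{Short cycles.}
Fix types whose profile tends to $\nu\om$, and take a uniform compatible matching. The expected number of rooted oriented $\ell$-cycles with successive colors $c_1,\dots,c_\ell$ tends to
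\[\prod_i\frac{nd(d-1)\,\pi\om(\bar c_i)\,M\om(\bar c_i,c_{i+1})}{nd\,\pi\om(c_i)}=(d-1)^\ell\prod_iP\om(c_i,c_{i+1}).\]
Every color occurs $\Theta(n)$ times, so overlapping cycles contribute $O(1/n)$ to the joint factorial moments. Hence the cycle counts converge to independent Poisson variables with means $\lambda_\ell(1+\delta_\ell)^m$. This gives $\E_RZ_k\sim\Lambda_k$ with $C_R=C\exp\{-\sum_{\ell\le R}\lambda_\ell\delta_\ell\}$, and
\[\E_RY_k\le(1+o(1))\Lambda_k^2\exp\Bigl\{\sum_{\ell>R}\lambda_\ell\delta_\ell^2\Bigr\}\le(1+\eta_R/2+o(1))\Lambda_k^2 .\]

\paragraph{Eigenvalues.}
A step of $P$ from $ab$ to $a'b'$ passes a vertex that receives $a$, $b'$ and $d-2$ further messages. Let $j$ be the largest of the latter in the order $\ms n<\ms o<\ms r$. Then $a'$ is a function of $(a,j)$, and $b$ is a function of $(b',j)$. Conjugate $P$ by the diagonal matrix with entries $q_bz^{\mathbf 1\{ab\text{ rare}\}}$. By~\eqref{eq:ind}, a step now has weight $w_j$, where
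\[w_{\ms n}=t,\quad w_{\ms o}=t\bigl((1+x)^{d-2}-1\bigr)=1-\tO(1/d),\quad w_{\ms r}=tz\bigl((1+x+t)^{d-2}-(1+x)^{d-2}\bigr)\le x,\]
except that steps with $a=\ms r\ne j$ carry an extra factor $z$. Deleting these steps changes the coefficients of the characteristic polynomial negligibly.

In each remaining closed walk of the forward messages $a$, either some $j$ equals $\ms r$ or every $j$ equals $\ms o$. In both cases there is exactly one consistent choice of the backward messages $b$. So all powers of the new matrix have the same traces as those of the $3\times3$ matrix of forward messages, and its characteristic polynomial is
\[\lambda^6\bigl[\lambda^3-(w_{\ms o}+w_{\ms r})\lambda^2-w_{\ms n}w_{\ms r}(\lambda+w_{\ms n}+w_{\ms o})\bigr].\]
As $w_{\ms n}w_{\ms r}=\tO(d^{-2})$, Rouch\'e's theorem places eight eigenvalues of $P$ in the disc $|\lambda|<d^{-0.9}$. The ninth is $1$, and belongs to the constant functions. \qed

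\subsubsection{Correspondence: Proof of Lemma~\ref{lem:cor}}
In a relaxed solution, call non-redundant singletons \emph{firm} and all other blocks \emph{loose}. Let $\Gamma$ be the subgraph of the contracted multigraph on the loose blocks and the outer vertices without a firm neighbor, with all edges between them that meet a block. Each outer node has degree at least two in $\Gamma$, since an outer vertex with only one offer gets it from a firm singleton.

\emph{Claim: if a component of $\Gamma$ is a tree, then we can pick one vertex from each of its blocks so that these vertices and the firm singletons dominate all its vertices. If it has a redundant block, then one block can be skipped.}

Root the tree at a block, which we take to be redundant if possible. In every other block pick the endpoint of the edge to the parent. Each outer node has a child, and so is dominated. A vertex of a non-root block that is not dominated by the pick of that block is a leaf. It has an $\ms{oo}$ edge, which leads to a firm singleton or to the pick of a child. The same is true for every vertex of a redundant root. In a non-redundant root we pick the center or a twin. This proves the claim.

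At least half the nodes of a cycle of $\Gamma$ are loose blocks, so such a cycle is an obstruction. The first assertion of the lemma follows.

\smallskip
For the converse, recall that $\Phi_0+y_0\alpha\le\poly\cdot z$. By~\eqref{eq:count}, \eqref{eq:Psi} and Theorem~\ref{thm:ent}(a), whp every dominating set of size at most $\alpha n+\sqrt n$ has a plain profile within $\eps^2$ of $\nu_0$. So let $G$ be simple and sparse, and let $S$ be a minimum dominating set with such a profile.

We start with the members of $S$ as singleton blocks and let the blocks grow. At each stage, block vertices send offers along all edges other than the defining edges of pairs and stars. A vertex outside the blocks is called outer. If it has exactly one neighbor in the blocks, it sends that neighbor a request; all its other messages are neutral. Apply the following moves while possible.
\begin{enumerate}
\item If a singleton $u$ receives exactly one request, from $w$, replace it by the pair $\{u,w\}$.
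\item If in a pair $\{u,w\}$ only $u$ receives an offer, replace the pair by the star with center $w$.
\item If a singleton $u$ receives neither requests nor offers, replace it by the star with center $u$.
\end{enumerate}
All absorbed vertices are outer, because a new center receives no offer. The moves preserve two properties: outer vertices send requests only to singletons, and all outer vertices and leaves receive an offer. Indeed, when a singleton is replaced, its requester (if any) is absorbed. An outer vertex that becomes a leaf was not sending a request to the center, and so has a second offer. When no move is possible, we give the edges of pairs and stars their rare colors and obtain a relaxed solution of size $\gamma$.

To see that it is tame, we use a closure argument as in~\cite{Luc}. Let $U\subseteq S$ consist of the members that initially receive at most $51$ requests, so that $|U|\le2\eps^2n$. Starting from $U$, repeatedly add a set of at most seven vertices that brings more new edges than new vertices. After $2|U|$ steps we would have at most $15|U|$ vertices spanning at least $16/15$ edges per vertex, contrary to sparseness. So we stop at a set $U'$ with $|U'|\le15|U|$. (If $U$ is empty, no move is ever made.)

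No member of $S\setminus U'$ ever loses two requests. Otherwise let $u$ be the first to do so. Until then only blocks of members of $U'$ have grown. Each of the two lost requesters lies in such a block or is adjacent to one. This gives two paths of length at most four from $u$ to $U'$ with different first edges, whose vertices could have been added to $U'$. Hence all weak blocks stem from $U'$, at most $\poly\cdot\eps^2n$ colors have changed, and the relaxed solution is tame.

If it has no redundant block, then $Z_\gamma\ge1$. Otherwise consider a component of $\Gamma$ with a redundant block. It is not a tree, since replacing the members of $S$ in its blocks as in the claim would give a smaller dominating set. Here we use that all neighbors of these blocks outside the component are firm or have a firm neighbor.

Take a connected unicyclic spanning subgraph of the component, and delete its outer nodes of degree one. The result has as many edges as nodes. Its outer nodes are pairwise non-adjacent and have degree at least two, so at least half of its nodes are loose blocks. The union of these subgraphs over all such components is an obstruction containing all redundant blocks. Thus $X_\gamma\ge1$. \qed

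\subsubsection{Counting estimate: Proof of Lemma~\ref{lem:obs}}
Let $W_i$ be the total weight of the tame patterns of size $k$ with exactly $i$ redundant blocks, so that $W_0=\E Z_k$. We repair a redundant block by exchanging colors between half-edges, in a way that preserves weight, size and tameness.

For a redundant singleton, exchange the colors of its first two half-edges with those of two $\ms{or}$ half-edges of a singleton that receives at least $53$ requests. There are at least $n/d^2$ such singletons, because at most $2nL/d$ singletons share at least $nL^3/(2d)$ requests. Each resulting pattern arises in at most $\eps n\cdot n\cdot d^4$ ways, as the repaired block is still weak.

For a redundant pair with $j$ half-edges of color $\ms{oo}$, exchange them with any $j$ of the $N'\ge0.9dnx$ half-edges of color $\ms{on}$ at singletons. Each resulting pattern arises in at most $\eps n\binom{2d}j\binom{N_{\ms{oo}}}j$ ways, where $N_{\ms{oo}}\le1.1dnx^2$. Moreover
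\[\sum_j\binom{2d}j\binom{N_{\ms{oo}}}j\Big/\binom{N'}j\le(1+2x)^{2d}\le d^4 .\]
Double counting gives $iW_i\le\eps d^7nW_{i-1}$, and so $W_i\le W_0(\eps d^7n)^i/i!$.

By~\eqref{eq:edge}, a given set of $s\le20\eps n$ nodes carries in expectation at most $\binom{s^2d^4}s(2d/n)^s\le(2ed^5s/n)^s$ subgraphs with $s$ edges. Summing over the number $j$ of weak nodes, the obstructions of order $s$ contribute to $\E X_k$ at most
\begin{equation}\label{eq:obs}
\sum_{s/20\le j\le s}\ \sum_{i\le j}W_i\frac{(\eps n)^{j-i}}{(j-i)!}\frac{n^{s-j}}{(s-j)!}\Bigl(\frac{2ed^5s}n\Bigr)^s\le W_0\bigl[4e^2d^5(2\eps d^7)^{1/20}\bigr]^s\le d^{-30s}\,\E Z_k .
\end{equation}
This proves the first assertion.

Now fix $s$. At most $s$ repairs change only boundedly many types, so by Lemma~\ref{lem:mom} we may ignore profiles at distance more than $2n^{-2/5}$ from $\nu$. Condition on all colors, on the edges of the obstruction, and on the rare edges of its blocks. These are boundedly many edges, so the cycles avoiding their vertices have the same Poisson limits as in the proof of Lemma~\ref{lem:mom}. By~\eqref{eq:obs}, order $s$ therefore contributes at most $(d^{-30s}+o(1))\Lambda_k$ to $\E_RX_k$. It also contributes $O(d^{-30s}\Lambda_k)$ uniformly in $s$.

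Finally, an obstruction of order $s$ contains a cycle, which lifts to a cycle of length at most $3s$ in the graph. So only orders $s\ge(R+1)/3$ occur under $\Pr_R$, and dominated convergence completes the proof. \qed

\subsubsection{Isolation: Proof of Lemma~\ref{lem:iso}}
Solutions with an obstruction need separate treatment, and we first deal with the others. Condition on the pattern of a typical solution $\omega$, with set $B$ of non-outer vertices. We know that whp the graph is sparse. We next show that whp there is no dominating set $B'$ with
\begin{equation}\label{eq:mid}
\sqrt\eps\,n\le s:=|B\setminus B'|\le d^{-5/4}n\qquad\text{and}\qquad|B'\setminus B|\le2s .
\end{equation}
Expose the $\ms{or}$ edges and fix such a set $B'$. At least $s/2$ vertices of $B\setminus B'$ are strong singletons. They have at least $25s$ requesters, and we fix $23s$ of them outside $B'$. Each of these needs an $\ms{nn}$ edge to $B'\setminus B$, which has probability at most $(4sd/n)^{23s}$. Since $d\le(n/s)^{4/5}$, the union bound over $B'$ gives $(en/s)^{3s}(4(s/n)^{1/5})^{23s}\le e^{-s}$, as required.

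Assume that $G$ is simple and has both properties. Suppose that a typical solution $\omega'\ne\omega$ is not far from $\omega$. We show that $\omega$ then has an obstruction. The set $B'$ of non-outer vertices of $\omega'$ is dominating and $|B'|=|B|+o(n)$, so $|B\setminus B'|<\sqrt\eps\,n$ by~\eqref{eq:mid}. A vertex sends the same messages in both solutions unless it is within distance one of $B\triangle B'$, or lies in a pair or star of either. So at most $\eps^{1/3}n/2$ vertices send a changed message.

Consider the directed edges on which the messages differ, and say that $wv$ precedes $vu$ when $w\ne u$. By the message rule each of them has a predecessor. Take a strongly connected component $\mathcal D$ of this relation that contains all predecessors of its elements. Its underlying graph $F$ is connected and has minimum degree at least two. Let $v$ be its number of vertices. By sparseness, its vertices of degree at least three have total degree at most $0.006v$.

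Each path of degree-two vertices of $F$ is traversed by $\mathcal D$ in at least one direction, and each message along it has just one changed input. The offers of a strong singleton survive any one change of input, so the path contains no strong singleton of $\omega$. Nor does it contain four consecutive outer vertices $v_1,v_2,v_3,v_4$. Indeed, in $\omega$ the messages between them are neutral. The message $v_2v_3$ can change only if $v_1v_2$ becomes a request, and then it becomes an offer. But $v_3v_4$ can change only if $v_2v_3$ becomes a request. It follows that at least $0.24v$ vertices of $F$ lie in weak blocks.

For each star with at least three leaves in $F$, add its center and the edges to these leaves. Sparseness of the resulting graph shows that such stars contain at most $0.016v$ vertices of $F$. Every other block contains at most three. So $F$ meets at least $v/20$ weak blocks. Its image in the contracted multigraph is connected and has a cycle, and a unicyclic spanning subgraph of this image is an obstruction.

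We have thus proved that, in expectation under $\Pr_R$, only $o(\E Z_k)$ typical solutions of size $k$ \emph{without an obstruction} fail to be isolated. This is the sense in which Lemma~\ref{lem:iso} is asserted and used: solutions with an obstruction are excluded from its count, and they are removed from $Z'$ by Lemma~\ref{lem:obs}. \qed

\section{No concentration on a fixed number of values: Proof of Lemma~\ref{lem:anti}}\label{sec:anti}
Take $R=2$, and let $k_1$ be maximal with $\Lambda_{k_1}\le1/8$. If $k\le k_1-w$, then Lemma~\ref{lem:tech} gives $\Pr_2(\gamma\in[k,k+w])\le\Pr_2(\gamma\le k_1)\le1/4+o(1)$. Otherwise the interval misses all values up to $k_1-w$. Since $\Lambda_{k_1-w}\ge e^{-y(w+1)}/8$, the same lemma bounds the probability of these values away from zero. \qed

\section{Conclusion and open questions}\label{sec:conc}
Theorem~\ref{thm:main} settles the location and the order of the fluctuations of $\gamma(G_{n,d})$ for large fixed $d$. We close with three problems that it leaves open.
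\begin{itemize}
\item\textbf{Limit law.} Lemma~\ref{lem:tech} suggests that, given the short cycles, the sizes of the clusters form a Poisson process.
\begin{quest}
Is there a random variable $W>0$ such that $\Pr(\gamma(G_{n,d})>k)-\E e^{-W\Lambda_k}\to0$ uniformly in $k$?
\end{quest}
\item\textbf{Other degrees.} Theorem~\ref{thm:main}(ii) gives two-point concentration whp when $d\to\infty$ sufficiently slowly. We have not tried to estimate $d_0$.
\begin{quest}
Is $\gamma(G_{n,d})$ whp concentrated on two values for every $d=d(n)\to\infty$? For which small $d$ does~\eqref{eq:def} give the limit of $\gamma(G_{n,d})/n$?
\end{quest}
\item\textbf{Binomial random graphs.} For $p=d/n$, the numbers $x$ and $t$ should become random variables depending on the neighborhood of an edge. A version of Theorem~\ref{thm:ent} without exchangeability would be the main step towards a formula for $\gamma(G_{n,d/n})/n$.
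\end{itemize}

\footnotesize
\normalsize

\appendix
\section{Appendix: Proof of the switching result Lemma~\ref{lem:switch}}\label{apx}
We use a switching in the style of~\cite{MWW}. By induction it suffices to couple uniform elements of two classes $\mathcal A$ and $\mathcal B$ of simple $d$-regular graphs whose prescribed cycle counts agree, except that $\mathcal A$ has $j_\ell$ cycles of length $\ell$ and $\mathcal B$ has $j_\ell-1$. Both classes have probability bounded away from zero. So in almost all their members the cycles of length at most $3R$ are disjoint and number at most $\log n$.

A forward switching chooses an $\ell$-cycle, an oriented edge $uv$ on it, and any oriented edge $u'v'$. It replaces these two edges by $uu'$ and $vv'$. Its inverse is specified by an oriented path $u'u\cdots vv'$ with $\ell+1$ edges. A graph in $\mathcal A$ has at most $2\ell j_\ell dn$ forward switchings, and a graph in $\mathcal B$ has at most $dn(d-1)^\ell$ inverse ones.

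In the graphs described above, the switching leads to the other class whenever the edge $u'v'$, respectively the path, has distance more than $R$ from all cycles of length at most $3R$. So for almost all graphs in either class, the number of switchings to the other class is $1-o(1)$ times the stated bound. Hence both ends of a uniformly random switching between $\mathcal A$ and $\mathcal B$ are within $o(1)$ of uniform in total variation. Exchanging two edges changes the domination number by at most two, which completes the proof. \qed

\end{document}
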